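\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sing}{Sing}

\title{Minimal Sylvester--Gallai configurations in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every large Sylvester--Gallai configuration in the complex plane is expected to be a Fermat configuration. Cohen proved this when nearly all the points lie on a curve of low degree. We prove it, with no assumption on the position of the points, for configurations that do not contain a substantially smaller approximate Sylvester--Gallai configuration. The main step is a structure theorem for complex point sets with few ordinary lines: either a positive proportion of the points lie on a curve of bounded degree, or a positive proportion of the triples lie in small subsets that again have few ordinary lines. The curve is found using heights in a number field. The conjecture remains open for non-minimal configurations.
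\end{abstract}

\maketitle

\section{Introduction}

A line is \emph{ordinary} for a finite set if it contains exactly two points of the set. In $\R^2$, every finite non-collinear set has an ordinary line. In $\CP^2$ there are non-collinear sets with none, called \emph{Sylvester--Gallai configurations}. The known ones are:
\begin{enumerate}[label=(\roman*)]
\item the \emph{Fermat} configurations, consisting for $m\ge3$ of the $3m$ points
\[
[0:1:-\zeta],\quad [-\zeta:0:1],\quad [1:-\zeta:0]\qquad(\zeta^m=1);
\]
\item the configurations of Klein and Wiman, on $21$ and $45$ points.
\end{enumerate}
The following folklore conjecture is recorded in \cite{Cohen25}.

\begin{conjecture}\label{conj}
Up to projective equivalence, all sufficiently large Sylvester--Gallai configurations in $\CP^2$ are Fermat configurations.
\end{conjecture}

The closest earlier result assumes that the points already lie near a cubic or some other fixed curve.

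\begin{theorem}[Cohen \cite{Cohen25}]\label{thm:cohen}
For each $d\ge2$ there are $\eta,n_0>0$ such that a Sylvester--Gallai configuration of $n\ge n_0$ points, with at most $\eta n$ points off some curve of degree $\le d$, is projectively equivalent to a Fermat configuration.
\end{theorem}

What has been missing is a way to produce the curve. Over $\R$, Green and Tao \cite{GT} get it from Euler's formula. Over $\C$, the general tools are the inequalities of Hirzebruch and Langer \cite{Hir,Langer} and their recent elementary and topological relatives \cite{KL,AG}. These restrict the number of lines of each size, but give no curve.

We produce the curve for configurations that are minimal in a robust sense. Call a nonempty finite set $S$ an \emph{$\eps$-configuration} if no line contains more than two thirds of $S$, and $S$ has at most $\eps|S|^2+1$ ordinary lines. Call $A$ \emph{$\eps$-minimal} if no subset of $A$ with at most $\frac23|A|$ points is an $\eps$-configuration. These notions depend only on which triples are collinear.

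\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $n_0(\eps)$ such that every $\eps$-minimal Sylvester--Gallai configuration of $n\ge n_0$ points in $\CP^2$ is projectively equivalent to a Fermat configuration.
\end{theorem}

The hypothesis is not vacuous. It follows from Pollard's theorem \cite{Pollard} that for an absolute $\eps>0$, the Fermat configurations with $m$ a large prime are $\eps$-minimal. We will not use this.

Theorem~\ref{thm:main} falls short of Conjecture~\ref{conj}. It shows that a large counterexample must contain a smaller approximate configuration, but we do not know how to rule out such hierarchies.

The main step needs no minimality, and it tolerates quadratically many ordinary lines.

\begin{theorem}[Coarse structure]\label{thm:coarse}
There are absolute constants $\delta,C>0$ such that the following holds for $0<\eps\le\frac13$ and $d=C\eps^{-12}$. Let $A\subset\CP^2$ be a non-collinear set of $n$ points, each lying on at most $\delta\eps n$ ordinary lines. Let $L$ be any line through two points of $A$. Then either
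\begin{enumerate}[label=(\roman*)]
\item some curve of degree $\le d$ contains at least $n/d$ points of $A\setminus L$, or
\item at least $\delta n^3$ ordered non-collinear triples of $A$ lie in $\eps$-configurations $S\subset A$ with $|S|\le\eps n$.
\end{enumerate}
\end{theorem}

Here is the idea. We may assume that $A$ is defined over a number field. Fix $p\in A$, and suppose that a non-collinear triple $p,x,y$ becomes collinear modulo a prime. Let $S$ be the set of points of $A$ that reduce onto this line. If two points of $S$ stay distinct modulo the prime, then any third point on their line also lies in $S$. So $S$ is an approximate configuration unless many of its points collide.

If (i) fails, an interpolation determinant shows that collisions are rare, apart from those inside large clusters. If (ii) fails too, the sets $S$ above are typically large. The same holds at the infinite places, with thin cones at $p$ in place of reduced lines. It follows that the projection of $A$ from $p$ is well spread at all places at once. Concretely, we get a rational function of high degree on the pencil at $p$ whose values on $A$ have unusually small height. Doing this for three centers gives many points of small height on a surface whose height is large. Such points must lie on a curve.

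The determinant argument is a form of Gallagher's larger sieve \cite{Gallagher}, as used in \cite{HV}. The last step is modeled on the proofs of the Bogomolov conjecture by Ullmo and Zhang \cite{Ullmo,Zhang98}. It uses an elementary case of Zhang's inequality \cite{Zhang95} and the positivity of the energy pairing \cite{FRL}, and we prove the versions we need. As I recall it, passing to a number field and applying the product formula is also a theme of recent work on distances, such as \cite{OpenAI}.

To get from a positive proportion of $A$ on a curve to nearly all of it, we use the method of Elekes and Szab\'o \cite{Elekes,ES} and the grid lemmas of \cite{Cohen25}. Theorem~\ref{thm:cohen} then finishes the proof.

\section{Notation}

Let $K$ be a number field. At each place $v$, let $|\cdot|_v$ extend the standard absolute value on $\Q$. The symbol $\sum_v$ always carries the weights $[K_v:\Q_v]/[K:\Q]$, so $\sum_v\log|a|_v=0$ for $a\in K^\times$. The height of $a$ is
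\[
h(a)=\sum_v\log^+|a|_v=\frac12\sum_v\bigl|\log|a|_v\bigr|.
\]
We put $\kappa_v=2$ at infinite places and $\kappa_v=0$ at finite places.

The norm $\|\cdot\|_v$ is Euclidean at infinite places and is the maximum norm at finite places. Points and lines are represented by vectors in $K^3$, with height $h(x)=\sum_v\log\|x\|_v\ge0$. The cross product gives the line through two points or the intersection of two lines, and $h(x\times y)\le h(x)+h(y)$. For $x\ne y$ put
\[
c_v(x,y)=-\log\frac{\|x\times y\|_v}{\|x\|_v\|y\|_v}\ge0,
\qquad\text{so that}\qquad \sum_vc_v(x,y)\le h(x)+h(y).
\]
The function $e^{-c_v}$ is a metric, and an ultrametric at finite places. We drop the subscript $v$ when the place is fixed.

Curves may be reducible. A collinear triple is \emph{proper} if its points are distinct. In Sections~\ref{sec:pencils} and~\ref{sec:coarse}, the constants implied by $\lesssim$ are absolute.

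\section{Three pencil lemma}\label{sec:pencils}

The functions $t_1=X_2/X_3$, $t_2=X_3/X_1$, $t_3=X_1/X_2$ are coordinates on the pencils of lines through the three coordinate points. They identify the plane minus the coordinate triangle with the surface $t_1t_2t_3=1$.

\begin{lemma}\label{lem:pencils}
Let $g_1,g_2,g_3\in\overline\Q(t)$ have degree $k\ge1$, with no zero or pole at $0$ or $\infty$. Let $H\ge1$ and $\tau\ge0$. Suppose that
\begin{enumerate}[label=(\alph*)]
\item all zeros and poles of the $g_i$ have height $\le H$;
\item $g_3(0)$ and $g_3(\infty)$ have height $\le\tau k$;
\item there is a finite set of algebraic points of $t_1t_2t_3=1$, not contained in a plane curve of degree $\le6k^3$, at which each $g_i(t_i)$ is finite and has height $\le\tau k$.
\end{enumerate}
Then the zeros $z_1,\dots,z_k$ of $g_3$ satisfy
\[
\frac1{k^2}\sum_{j,j'}h(z_j/z_{j'})\lesssim\tau+\sqrt{H(\tau+1/k)}.
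\]
\end{lemma}

\subsection{Random roots}
Write $g=P/Q$ with $P,Q$ coprime of degree $k$, and fix a place $v$. A \emph{random root} of $g$ is a uniformly chosen root $\alpha$ of $P-uQ$. At an infinite place, $u$ is uniform on the unit circle. At a finite place, $u$ is an indeterminate, with the Gauss norm extended to an algebraic closure. Independent random roots use independent $u$'s, which at a finite place means separate indeterminates.

For a polynomial $F$ in the $u$'s, put $m_v(F)=\E\log|F|_v$. This is the logarithm of the Mahler measure or of the Gauss norm. In both cases $m_v(a-ub)=\log\max(|a|,|b|)$.

Let $\alpha,\alpha'$ be independent random roots of $g$, and let $P^{\rm top},Q^{\rm top}$ be the leading coefficients. Put
\begin{gather*}
\lambda=\tfrac1k\log\max(|P^{\rm top}|,|Q^{\rm top}|),\qquad \xi=\log|\alpha|,\qquad e=\E\xi,\\
I=\E\log|\alpha-\alpha'|,\qquad w=\E|\xi-\xi'|.
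\end{gather*}
Since $\Res(P-uQ,P-u'Q)=\pm(u-u')^k\Res(P,Q)$, we have
\begin{equation}\label{eq:res}
k^2(2\lambda+I)=\log|\Res(P,Q)|,\qquad k(\lambda+e)=\log\max(|P(0)|,|Q(0)|).
\end{equation}
If $\beta$ is an independent random root of another such function, and $G_\alpha,G_\beta$ are the distribution functions of $\log|\alpha|,\log|\beta|$, then
\begin{equation}\label{eq:energy}
2\E\log|\alpha-\beta|\ge\E\log|\alpha-\alpha'|+\E\log|\beta-\beta'|+\|G_\alpha-G_\beta\|_{L^2(\R)}^2.
\end{equation}
We prove this in the appendix.

\subsection{Proof of Lemma~\ref{lem:pencils}}
We add a subscript $i$ to the objects attached to $g_i$. Define
\[
F(u_1,u_2,u_3)=\prod_{i=1}^3(P_i^{\rm top}-u_iQ_i^{\rm top})^{k^2}\prod_{\alpha_1,\alpha_2,\alpha_3}(\alpha_1\alpha_2\alpha_3-1),
\]
where $\alpha_i$ runs over the roots of $P_i-u_iQ_i$. This is a polynomial of degree $\le k^2$ in each variable. It defines the image of the closure of $t_1t_2t_3=1$ under the finite map $(g_1,g_2,g_3)$ of $(\mathbb P^1)^3$. The image is irreducible, so $F$ is a constant times $F_0^j$ with $F_0$ irreducible. Take $K$ large enough to contain everything in sight, and put $h(F)=\sum_vm_v(F)=j\,h(F_0)$.

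\bigskip\noindent\textbf{Step 1: The surface has small height.}
Let $D=\lfloor k^2/j\rfloor$. Let $U$ be the space of polynomials of degree $<2D$ in each $u_i$, with the monomial basis. Let $W\subset U$ consist of the multiples of $F_0$. Then $\dim W\ge D^3$ and $\dim U=8D^3$. Recall that the height of a subspace is the height of the wedge of a basis.

We claim that $h(W)\ge\dim W\cdot h(F_0)$. Use the basis of $W$ consisting of $F_0$ times monomials. At a finite place, the wedge has logarithmic norm $\dim W\cdot m_v(F_0)$ by Gauss's lemma.

At an infinite place, diagonalize the form $f\mapsto\int|F_0f|^2$ on the span of these monomials, integrating over the unit torus. This gives an orthonormal basis $f_a$ with $\sum_a|f_a|^2=\dim W$ on the torus. By Jensen's inequality, the logarithm of the Gram determinant is
\[
\sum_a\log\int|F_0|^2|f_a|^2\ge\sum_a\int|f_a|^2\log|F_0|^2=2\dim W\cdot m_v(F_0).
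\]
This proves the claim.

An element of $U\setminus W$ pulls back to a nonzero rational function on the plane, with numerator of degree $\le6Dk\le6k^3$. So by (c), the annihilator of $W$ is spanned by evaluations at points $(g_i(t_i))_i$ from the given set. Each evaluation vector has height at most $6D\tau k+\frac32\log2D$. A subspace and its annihilator have the same height \cite[\S2.8]{BG}, so Hadamard's inequality gives $h(F_0)\le8(6D\tau k+\frac32\log2D)$. Since $jD\le k^2$,
\begin{equation}\label{eq:upper}
h(F)\lesssim k^3(\tau+1/k).
\end{equation}

\bigskip\noindent\textbf{Step 2: The height bounds an energy.}
Fix $v$, and let $\alpha_1,\alpha_2,\alpha_3$ be independent random roots. Then
\[
m_v(F)/k^3=\lambda_1+\lambda_2+\lambda_3+\E\log|\alpha_1\alpha_2\alpha_3-1|.
\]
Condition on $\alpha_3$, and apply \eqref{eq:energy} to $\alpha_1$ and $\beta=1/(\alpha_2\alpha_3)$. We have $\E\log|\beta-\beta'|=I_2-2e_2-\xi_3$ and $\log|\alpha_1\alpha_2\alpha_3-1|=\xi_2+\xi_3+\log|\alpha_1-\beta|$. Averaging over $\alpha_3$ gives
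\[
\frac{2m_v(F)}{k^3}\ge(2\lambda_1+I_1)+(2\lambda_2+I_2)+\lambda_3+(\lambda_3+e_3)+\mathcal E_v,
\]
where $\mathcal E_v=\E_{\alpha_3}\|G_{\alpha_1}-G_\beta\|_2^2$.

Now sum over $v$ and use \eqref{eq:res}. The first two terms sum to zero by the product formula. The next two sum to $(h(g_3(\infty))+h(g_3(0)))/k\ge0$. So by \eqref{eq:upper},
\begin{equation}\label{eq:smallenergy}
\sum_v\mathcal E_v\lesssim\tau+1/k.
\end{equation}

\bigskip\noindent\textbf{Step 3: The energy bounds the spread.}
Let $G$ be the distribution function of $-\xi_2$. For two independent values of $\alpha_3$, the functions $G_\beta$ are translates of $G$ that differ by a shift of $\sigma=|\xi_3-\xi_3'|$. By the triangle inequality,
\[
\mathcal E_v\ge\tfrac14\E\|G-G(\cdot-\sigma)\|_2^2.
\]
By Markov's inequality, some interval $J$ of length $4w_2$ contains $-\xi_2$ with probability $\ge\frac12$. The function $G(r)-G(r-\sigma)$ is at least $\Pr(-\xi_2\in J\cap(r-\sigma,r])$. The latter has integral $\ge\sigma/2$ and is supported in an interval of length $4w_2+\sigma$. Hence
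\[
\mathcal E_v\ge\frac1{16}\,\E\frac{\sigma^2}{4w_2+\sigma}.
\]
Put $W_i=\sum_vw_i$. Since $\E\sigma=w_3$, Cauchy--Schwarz gives
\begin{equation}\label{eq:spread}
W_3^2\le16\,(4W_2+W_3)\sum_v\mathcal E_v.
\end{equation}

\bigskip\noindent\textbf{Step 4: Computing the spread.}
Drop the subscript $i$. For $r\in\R$ put $\Phi(r)=\lambda+\E\max(\xi,r)$. By Jensen's formula, $k\Phi(r)$ is the mean of $\log\max(|P|,|Q|)$ on the circle $|t|=e^r$. At a finite place, this mean is read as a Gauss norm.

Let $k\Phi_P(r)$ and $k\Phi_Q(r)$ be the means of $\log|P|$ and $\log|Q|$. At an infinite place, the maximum of $|P|$ on the circle is at most $2^ke^{k\Phi_P}$. So at every place
\[
\Phi_P\le\Phi\le\max(\Phi_P,\Phi_Q)+\kappa_v.
\]
We also have $\E|\xi-r|=2\Phi(r)-\lambda-(\lambda+e)-r$, and the same identity holds for a uniformly chosen zero of $P$, or of $Q$.

The upper bound for $\Phi$ at $r=0$ shows that $\E|\xi|$ is at most $2\kappa_v$ plus the averages of $|\log|z||$ over the zeros and over the poles of $g$. By (a), $W_i\lesssim H$.

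The lower bound for $\Phi$ gives
\[
\E|\xi-r|\ge\frac1k\sum_j\bigl|\log|z_j|-r\bigr|-\frac1k\Bigl(\log^+\frac1{|g(0)|}+\log^+\frac1{|g(\infty)|}\Bigr).
\]
The first term on the right is at least $\frac1{2k^2}\sum_{j,j'}|\log|z_j/z_{j'}||$, and $w\ge\min_r\E|\xi-r|$. Summing over $v$ and using (b),
\[
W_3\ge\frac1{k^2}\sum_{j,j'}h(z_j/z_{j'})-2\tau.
\]
Together with \eqref{eq:smallenergy} and \eqref{eq:spread}, this proves the lemma. \qed

\section{Coarse structure}\label{sec:coarse}

In this section we prove Theorem~\ref{thm:coarse}. Let $\delta$ be a small absolute constant, and set
\[
s=\lceil1/(\delta\eps)\rceil,\qquad\theta=\delta\eps/s,\qquad k=\lceil(\delta\theta)^{-2}\rceil,\qquad d=\lceil6k^3/\delta\rceil.
\]
Then $d\le C\eps^{-12}$, and it suffices to prove the theorem with this $d$. Suppose that (i) and (ii) both fail. With $Y=A\setminus L$, we have
\begin{equation}\label{eq:generic}
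\text{every curve of degree $\le d$ contains fewer than $n/d$ points of $Y$.}
\end{equation}
In particular $n>d$. Joining a point of $Y$ to $A\cap L$ shows that $|Y|\ge|A\cap L|-\delta\eps n$, so $|Y|\ge n/3$.

The collinearity pattern of $A$ and property \eqref{eq:generic} are constructible conditions defined over $\Q$. So we may assume that $A$ is defined over a number field $K$.

Random points are independent and uniform in $Y$ unless we say otherwise. A tuple is \emph{general} if its points are distinct and no three are collinear. By \eqref{eq:generic}, a random $j$-tuple is general with probability $1-O(j^3/d)$.

\subsection{Choosing coordinates}
Let $\overline H$ be the mean height of the cross-ratio of the lines from one random point to four others, with non-general tuples contributing $0$. Let $H=1+\max_{x\in A}h(x)$. Any such cross-ratio has height $\lesssim H$.

\begin{lemma}\label{lem:coords}
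After a projective transformation, $H\lesssim\overline H$.
\end{lemma}
\begin{proof}
Zagier \cite{Zagier} proved that $h(z)+h(1-z)\ge\frac12\log\frac{1+\sqrt5}2$ for algebraic $z\notin\{0,1,e^{\pm i\pi/3}\}$. Our random cross-ratio $z$ has the same distribution as $1-z$, and takes any given value with probability $O(1/d)$. So $\overline H\gtrsim1$.

Send four general points of $Y$ to the standard frame. Then $t_1(x)$ and $t_2(x)$ are cross-ratios, and $h(x)\le h(t_1(x))+h(t_2(x))+O(1)$. For a suitable choice of the four points, Markov's inequality shows that $99\%$ of $Y$ has height $\lesssim\overline H$. Call these points \emph{low}.

Let $z\in A\cap L$. The lines through $z$ partition $Y$ into classes of size $<n/d$, at most $\delta\eps n$ of which are singletons. In any other class with fewer than two low points, at least half of the points are not low. So at least two classes contain two low points. Thus $z$ is the intersection of two lines of height $\lesssim\overline H$, and $h(z)\lesssim\overline H$.

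Now call the points of $A\cap L$ low as well, and repeat the argument for $z\in Y$ with the partition of $A\setminus\{z\}$.
\end{proof}

\subsection{Collisions}
We read $c_v(x,x)$ as $0$.

\begin{lemma}\label{lem:collisions}
There are functions $D_v:Y\to[0,\infty)$ such that, with $c_v^+(x,y)=(c_v(x,y)-D_v(x))_+$,
\[
\sum_v\E_{x\in Y}D_v(x)\lesssim sH,\qquad\sum_v\E_{x\in Y,\,y\in A}\,c_v^+(x,y)\lesssim H/s.
\]
\end{lemma}
\begin{proof}
Let $N=\binom{s+2}2$, and take random points $x_1,\dots,x_N$. Let $V$ be the determinant whose $i$th row lists the monomials of degree $s$ at $x_i$. By \eqref{eq:generic}, $V=0$ with probability $\le3N/d$.

Fix $v$ and scale the $x_i$ to unit vectors. For $j<i$, subtracting a suitable multiple of row $j$ from row $i$ leaves a row of norm at most $e^{-c_v(x_i,x_j)}$, times $2s$ at an infinite place. These operations together form a unitriangular transformation. So if $V\ne0$, Hadamard's inequality and the product formula give
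\[
\sum_v\sum_{i\ge2}\max_{j<i}c_v(x_i,x_j)\le NsH+N\log2s.
\]
The left side is always at most $2N^2H$, and $d\gtrsim N^2$. So its expectation is $\lesssim NsH$.

Let $\mu_{v,x}(r)$ be the proportion of $y\in Y$ with $c_v(x,y)>r$. For $i>N/2$, conditionally on $x_i=x$, the maximum exceeds $r$ with probability $\gtrsim\min(1,N\mu_{v,x}(r))$. Therefore
\[
\sum_v\E_x\int_0^\infty\min(1,N\mu_{v,x}(r))\,dr\lesssim sH.
\]
Let $D_v^0(x)=\inf\{r\ge0:\mu_{v,x}(r)\le1/N\}$. The integral equals
\[
D_v^0(x)+N\,\E_{y\in Y}(c_v(x,y)-D^0_v(x))_+.
\]
This handles $y\in Y$.

For $y\in L$ we have $c_v(x,y)\le D_v^1(x):=-\log\bigl(|L(x)|_v/(\|L\|_v\|x\|_v)\bigr)$, and $\sum_vD_v^1(x)=h(L)+h(x)\le3H$. Take $D_v=D_v^0+D_v^1$.
\end{proof}

\subsection{Cones}
Fix $p\in Y$. For $x,y\ne p$, measure how close their directions from $p$ are by
\[
\rho_v(x,y)=-\log\frac{|\det(p,x,y)|_v\,\|p\|_v}{\|p\times x\|_v\,\|p\times y\|_v}\in[0,\infty].
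\]
If $p,x,y$ are not collinear, this equals $c_v(p\times x,p\times y)$, so $\sum_v\rho_v(x,y)\le4H$. In that case let $z$ be a third point on the line $xy$. Then $|\det(p,x,z)|/\|x\times z\|=|\det(p,x,y)|/\|x\times y\|$, which gives
\begin{equation}\label{eq:closure}
\begin{split}
\rho(x,z)&=\rho(x,y)+c(p,y)+c(x,z)-c(x,y)-c(p,z)\\
&\ge\rho(x,y)-c(x,y)-c(p,z).
\end{split}
\end{equation}

Say that $x$ is \emph{$r$-sparse} if at most $\theta n$ points $y\in A\setminus\{p\}$ have $\rho_v(x,y)\ge r-\kappa_v$. Let $R_v(x)$ be the infimum of such $r\ge0$. At most $n/d+1\le\theta n/2$ points have $\rho_v(x,y)=\infty$, so Markov's inequality gives
\begin{equation}\label{eq:R}
\sum_vR_v(x)\lesssim H/\theta.
\end{equation}
Put $M_v(p,x,y)=(\rho_v(x,y)-R_v(x))_+$ if $p,x,y$ are not collinear, and $M_v=0$ otherwise. The next lemma is where we use the failure of (ii).

\begin{lemma}\label{lem:cones}
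For random $p,x,y\in Y$, we have $\sum_v\E M_v(p,x,y)\lesssim\delta H$.
\end{lemma}
\begin{proof}
Fix $p$ and $v$. For each $r\ge0$ we partition the pencil at $p$ into cells of diameter $\le e^{-r}$.
\begin{itemize}
\item At a finite place, the cells are the classes of the equivalence relation $\rho\ge r$.
\item At an infinite place, the pencil with metric $e^{-\rho}$ is isometric to a sphere in $\R^3$. We cut it by a randomly translated grid of cubes of side $e^{-r}/\sqrt3$. The directions of $x$ and $y$ are separated with probability at most $3e^{r-\rho(x,y)}$.
\end{itemize}
A cell is \emph{admissible} if it contains the direction of an $r$-sparse point of $A$.

Let $A_p$ be the set of $x\in A\setminus\{p\}$ for which the line $px$ is not ordinary. It misses at most $\delta\eps n$ points of $A\setminus\{p\}$. The \emph{cone} $S$ of an admissible cell consists of $p$ and the points of $A_p$ whose direction lies in the cell. Thus $|S|\le\theta n+1\le\eps n$, and no ordinary line of $S$ passes through $p$.

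Let $W(S)$ count the ordered pairs in $S\cap Y$ that are not collinear with $p$. Let $\Delta(S)$ count the ordered pairs in $S$ that span an ordinary line of $S$ other than $L$.

\bigskip\noindent\textbf{Part 1: Either $S$ is an $\eps$-configuration or $\Delta(S)\ge\eps W(S)$.}
Assume $W(S)>0$. Suppose that a line $\Lambda$ contains more than two thirds of $S$. Then $p\in\Lambda$, since otherwise each point of $S\cap\Lambda$ would have its own partner in $S\setminus\Lambda$ on the line joining it to $p$.

Each $x\in S\setminus\Lambda$ is joined to $S\cap\Lambda$ by at least $|S|/3+1$ ordinary lines of $S$, and at most one of them is $L$. So $\Delta(S)\ge\frac23|S\setminus\Lambda||S|\ge W(S)/3$.

If there is no such $\Lambda$ and $S$ is not an $\eps$-configuration, then $S$ has more than $\eps|S|^2$ ordinary lines other than $L$. This proves Part 1.

\bigskip\noindent\textbf{Part 2: Bounding $M$ by $W$.}
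For each $x$, at most $\theta n$ points $y$ have $M(p,x,y)>0$. If $R(x)<r<\rho(x,y)-\kappa_v$, then $x$ and $y$ lie in a common admissible cell with probability $\ge\frac12$. So, summing over $x,y\in Y\cap A_p$,
\[
\sum_{x,y}M(p,x,y)\le\kappa_v\theta n^2+2\int_0^\infty\E\sum_SW(S)\,dr,
\]
where $S$ runs over the cones at level $r$.

A given pair shares a cell only when $r\le\rho(x,y)$, and $\sum_v\rho_v(x,y)\le4H$. We can therefore discard any family of $O(\delta n^3)$ triples $(p,x,y)$ at a cost of $O(\delta H)$ in the lemma. This accounts for the triples with $x$ or $y$ outside $A_p$. Since (ii) fails, it also accounts for all cones that are $\eps$-configurations. By Part 1, it remains to show that
\begin{equation}\label{eq:goal}
\sum_v\E_p\int_0^\infty\E\sum_S\Delta(S)\,dr\lesssim\delta\eps Hn^2.
\end{equation}

\bigskip\noindent\textbf{Part 3: Bounding $\Delta$ by collisions.}
For distinct $x,y\in A$, choose $z$ uniformly among the other points of $A$ on the line $xy$, if there are any. If $(x,y)$ is a uniform pair, then by symmetry $z$ takes each value with probability $\le1/n$. So the probability that $z$ does not exist, or lies outside $A_p\cup\{p\}$, is $O(\delta\eps)$. As in Part 2, these choices contribute $O(\delta\eps Hn^2)$ to \eqref{eq:goal}.

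For any other choice, if $(x,y)$ is counted by $\Delta(S)$, then $z$ lies in a different cell from $x$, and $r\le\rho(x,y)$. By \eqref{eq:closure}, the integral over $r$ of the probability of this event is at most
\begin{equation}\label{eq:window}
c(x,y)+c(p,z)+2\kappa_v.
\end{equation}

Call $(x,y)$ \emph{close} if at most $\theta n$ points $w$ satisfy $\rho(x,w)\ge\rho(x,y)$, and likewise with $x,y$ exchanged. Each point is close to at most $\theta n$ others. Two points in a common admissible cell are close, by the triangle inequality and the definition of sparseness. A pair counted by $\Delta(S)$ does not lie on $L$, so at the cost of a factor $2$ we may take $x\in Y$.

Bound \eqref{eq:window} by $D(x)+D(p)+2\kappa_v+c^+(x,y)+c^+(p,z)$, and sum over close pairs. The first three terms gain a factor $\theta$. By Lemma~\ref{lem:collisions}, the contribution to \eqref{eq:goal} is
\[
\lesssim(\theta s+1/s)Hn^2\lesssim\delta\eps Hn^2.\qedhere
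\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:coarse}}
Take random points $p_1,p_2,p_3,x_0,a_1,\dots,a_k,b_1,\dots,b_k$. They are general with probability $1-O(\delta)$. When they are, put
\[
g_i(x)=\prod_{j=1}^k\frac{\det(p_i,a_j,x)\det(p_i,b_j,x_0)}{\det(p_i,b_j,x)\det(p_i,a_j,x_0)}.
\]
Let $x$ be a further random point, or one of the other two centers. With $\rho_v$ taken from the center $p_i$,
\[
\log|g_i(x)|_v=\sum_j\bigl(\rho_v(x,b_j)-\rho_v(x,a_j)\bigr)-\sum_j\bigl(\rho_v(x_0,b_j)-\rho_v(x_0,a_j)\bigr).
\]
Replace $\rho_v$ by $0$ on collinear triples, and split it as $\min(\rho_v,R_v(x))+M_v$. Given $p_i$ and $x$, the truncated differences are independent, have mean zero, and are bounded by $R_v(x)$. So the first sum has mean absolute value at most $\sqrt k\,R_v(x)+2k\,\E_aM_v(p_i,x,a)$. The second sum is treated in the same way.

By \eqref{eq:R} and Lemma~\ref{lem:cones}, with non-general tuples contributing $0$,
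\begin{equation}\label{eq:smallg}
\E\,h(g_i(x))\lesssim\sqrt k\,H/\theta+k\delta H\lesssim k\delta H.
\end{equation}

Let $t_1,t_2,t_3$ be the coordinates of Section~\ref{sec:pencils} in the frame $p_1,p_2,p_3,x_0$. Then $g_i$ is a rational function of $t_i$ of degree $k$. Its zeros $t_i(a_j)$ and poles $t_i(b_j)$ are cross-ratios, so they have height $\lesssim H$. Its values at $0$ and $\infty$ are its values at the other two centers. Put
\[
T=\frac1{k^2}\sum_{j,j'}h\bigl(t_3(a_j)/t_3(a_{j'})\bigr).
\]
For $j\ne j'$, the ratio is the cross-ratio of the lines from $p_3$ to $p_1,p_2,a_j,a_{j'}$. So $T\lesssim H$ always, while $\E T\ge\overline H-O(\delta H)\gtrsim H$ by Lemma~\ref{lem:coords}. Thus $T\gtrsim H$ with probability bounded below by an absolute constant.

By \eqref{eq:smallg} and Markov's inequality, we can fix a general sample and $\tau\lesssim\delta H$ such that
\begin{itemize}
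\item $T\gtrsim H$;
\item $g_3(0)$ and $g_3(\infty)$ have height $\le\tau k$;
\item at least half of the points $x\in Y$ are general with respect to the sample and have $h(g_i(x))\le\tau k$ for all $i$.
\end{itemize}
By \eqref{eq:generic}, these points do not lie on a curve of degree $6k^3$. Lemma~\ref{lem:pencils} now gives $T\lesssim\sqrt\delta\,H$. This is a contradiction if $\delta$ is small enough. \qed

\section{Chords of curves}

From now on, implied constants may depend on the fixed degrees and densities. We use the following results.

\begin{theorem}[Raz--Sharir--de Zeeuw {\cite[Theorem 6.1]{RSZ}}]\label{thm:rsz}
Three sets of size $\le n$ on irreducible curves of degree $\le d$ determine $O_d(n^{11/6})$ proper collinear triples, unless the union of the curves is a line or a cubic.
\end{theorem}

\begin{theorem}\label{thm:rich}
Fix $\kappa,\eta>0$ and $d$, and let $B\subset\C$ have size $\le n$. Then $O(n^{1+\eta})$ irreducible curves of degree $\le d$, and $O(n)$ lines, contain at least $\kappa n$ points of $B\times B$.
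\end{theorem}
These bounds are immediate from the incidence theorem of Sheffer, Szab\'o and Zahl \cite{SSZ} and from the complex Szemer\'edi--Trotter theorem \cite{Toth}.

\begin{theorem}[Petridis--Roche-Newton--Rudnev--Warren \cite{PRRW}]\label{thm:affine}
Let $\Phi$ be a set of $n$ invertible maps $t\mapsto at+b$ over $\C$, with at most $m$ of the pairs $(a,b)$ on any line. Then $\varphi_1^{-1}\varphi_2=\varphi_3^{-1}\varphi_4$ has $O(m^{1/2}n^{5/2}+mn^2)$ solutions in $\Phi$.
\end{theorem}

A line or conic with one or two points removed is isomorphic to the group $\C$ or $\C^\times$. Following \cite{Cohen25}, a finite subset $Q$ of such a punctured curve is a \emph{$C$-grid} if $|Q-Q|\le C|Q|$ in this group.

\begin{lemma}[{\cite[\S5]{Cohen25}}]\label{lem:grids}
There are absolute constants $C_0,c_0>0$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item Let $V_1,V_2,V_3$ be the components of a reducible cubic $X$, with a conic listed twice. Suppose that sets $B_j\subset V_j\setminus\Sing X$ of size $\le n$ determine $\kappa n^2$ proper collinear triples. Then $B_1$ contains a $(C_0/\kappa)^{C_0}$-grid of $V_1\setminus\Sing X$ with at least $(\kappa/C_0)^{C_0}n$ points.
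\item Two $C$-grids of size $\le n$ in distinct punctured curves share at most $C_0(Cn)^{1-c_0}$ points.
\end{enumerate}
\end{lemma}

We need a version of Theorem~\ref{thm:rsz} in which the third set is arbitrary.

\begin{lemma}\label{lem:chords}
Let $\Gamma_1,\Gamma_2$ be irreducible curves of degree $\le d$ that are not the same line. Let $B_i\subset\Gamma_i$ and $R\subset\CP^2\setminus(\Gamma_1\cup\Gamma_2)$ have size $\le n$. Suppose that $B_1\times B_2\times R$ contains at least $\kappa n^2$ proper collinear triples, and that $n$ is large in terms of $d,\kappa$. Then some line contains $\gtrsim_{d,\kappa}n$ points of $R$.
\end{lemma}
\begin{proof}
Each $r\in R$ lies in $O(n)$ triples. So we may assume that $|R|\gtrsim n$ and that each $r$ lies in $\gtrsim n$ triples. By Cauchy--Schwarz, for $\gtrsim n^2$ pairs $r\ne r'$ there are $\gtrsim n$ pairs $(x,x')\in B_1^2$ such that
\begin{equation}\label{eq:compose}
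\text{the lines $xr$ and $x'r'$ contain a common point $y\in\Gamma_2\setminus\{x,x'\}$.}
\end{equation}

\bigskip\noindent\textbf{Case 1: Both curves are lines.}
Write $\Gamma_1=\{[t:0:1]\}$ and $\Gamma_2=\{[t:1:0]\}$, omitting their common point. Projection from $r=[r_1:r_2:r_3]$ is the map $\varphi_r(t)=(r_1-r_3t)/r_2$. Its coefficients are affine coordinates of $r$.

For each pair as above, the graph of $\varphi_{r'}^{-1}\varphi_r$ is a line with $\gtrsim n$ points of $B_1^2$. There are $O(n)$ such lines. So the equation in Theorem~\ref{thm:affine} has $\gtrsim n^3$ solutions, and the lemma follows.

\bigskip\noindent\textbf{Case 2: $\Gamma_2$ is not a line.}
Fix a small $\eta>0$. We first find a curve of bounded degree with $\gtrsim n^{1-\eta}$ points of $R$.

Condition \eqref{eq:compose} defines a curve of bounded degree in $\Gamma_1\times\Gamma_1$, with finite fibers over both factors. For each pair $(r,r')$ above, some irreducible component $\gamma$ contains $\gtrsim n$ points of $B_1^2$. Project both factors to $\C$ by a generic linear function. Each image curve comes from $O(1)$ curves $\gamma$, so Theorem~\ref{thm:rich} allows only $O(n^{1+\eta})$ of them. Thus a single $\gamma$ occurs for $\gtrsim n^{1-\eta}$ pairs.

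Given $\gamma$ and $r$, the lines $x'y$ form $O(1)$ irreducible families, and $r'$ is the common point of one of them. So there are $O(1)$ choices of $r'$. Let $\Pi$ be the set of $r\notin\Gamma_1\cup\Gamma_2$ for which $\gamma$ occurs with some $r'\ne r$ off these curves. This is a constructible set of bounded complexity, and it contains $\gtrsim n^{1-\eta}$ points of $R$. It suffices to show that $\Pi$ is not Zariski dense.

Suppose it is. Then the tuples $(r,r',x,x',y)$ with $(x,x')\in\gamma$ satisfying \eqref{eq:compose} have a three-dimensional component that maps dominantly to the variety of flags $(r,\ell)$, where $\ell$ is the line $xy$. Near a generic point, $r'$ is a function of $r$, the points $x,y$ are functions of $\ell$, and $x'$ is a function of $x$.

Hence $\ell\mapsto x'y$ is a local biholomorphism of the dual plane that takes pencils to pencils. By the local fundamental theorem of projective geometry, it is induced by a projective transformation $\psi$, and $\psi(r)=r'$. Lines through $y$ go to lines through $y$, so $\psi$ fixes $\Gamma_2$ pointwise. As $\Gamma_2$ is not a line, $\psi$ is the identity. This contradicts $r'\ne r$.

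So some irreducible curve $\Lambda\ne\Gamma_1,\Gamma_2$ of bounded degree contains $\gtrsim n^{1-\eta}$ points of $R$, and these lie in $\gtrsim n^{2-\eta}$ triples. By Theorem~\ref{thm:rsz}, $\Gamma_1=\Gamma_2$ is a conic and $\Lambda$ is a line.

Remove $\Lambda$ from $R$ and repeat. For any fixed $J$, either some line contains $\gtrsim_Jn$ points of $R$ and we are done, or we obtain $J$ distinct such lines $\Lambda_j$. For each $j$ there are $\ge c_1n$ points of $B_1$ that each lie in $\gtrsim n^{1-\eta}$ triples with third point on $\Lambda_j$. Here $c_1$ is independent of $J$. If $J>2/c_1$, two of these sets, say for $\Lambda_1$ and $\Lambda_2$, share a set $Q$ of size $\gtrsim n$.

Apply Lemma~\ref{lem:grids}(a) twice. We obtain $Q''\subset Q'\subset Q$ of size $n^{1-O(\eta)}$ that are $n^{O(\eta)}$-grids in $\Gamma_1\setminus\Lambda_2$ and $\Gamma_1\setminus\Lambda_1$ respectively. These punctured conics are distinct, so for small $\eta$ this contradicts Lemma~\ref{lem:grids}(b).
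\end{proof}

\section{Concluding the argument}

We may assume $\eps\le\frac13$. Suppose that Theorem~\ref{thm:main} fails for a sequence of $\eps$-minimal Sylvester--Gallai configurations $A$ with $n=|A|\to\infty$.

For each degree, order the irreducible curves by how many points of $A$ they contain. Pass to a subsequence along which the proportion of $A$ on the $j$th curve of each degree converges. Call a curve \emph{heavy} if this limit, its \emph{mass}, is positive. List the heavy curves as $\Gamma_1,\Gamma_2,\dots$; the list may be infinite. Distinct curves of bounded degree share $O(1)$ points, so the total mass $\mu$ is at most $1$. Put
\[
Z_J=A\cap(\Gamma_1\cup\dots\cup\Gamma_J),
\]
and let $\tau_J\to0$ be the total mass of the remaining heavy curves.

Apply Theorem~\ref{thm:coarse} with $L$ a line containing the most points of $A$. Minimality excludes (ii). So there is a heavy curve that is not a line, or there are two heavy lines. In either case there is $\alpha>0$ such that, for all large $J$, every line misses at least $\alpha n$ points of $Z_J$.

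\subsection{The heavy curves have full mass}
Suppose that $\mu<1$. Fix $J$ and $\kappa>0$. By Lemma~\ref{lem:chords}, for $J'$ large enough there are at most $\kappa n^2$ proper collinear triples in $Z_J\times Z_J\times(A\setminus Z_{J'})$. Otherwise some line would contain $\gtrsim_{J,\kappa}n$ points outside $Z_{J'}$, which is impossible for large $J'$.

Each ordinary line of $Z_J$ contains another point of $A$. A point of $Z_{J'}\setminus Z_J$ lies on at most $n$ of these lines. Since $\kappa$ is arbitrary, $Z_J$ has at most $(\tau_J+o(1))n^2$ ordinary lines.

If a line contained more than two thirds of $Z_J$, then $Z_J$ would have at least $\alpha n|Z_J|/3\ge\alpha^2n^2/3$ ordinary lines. So for large $J$, the set $Z_J$ is an $\eps$-configuration.

As $\mu<1$, some point $w\in A\setminus Z_{J'}$ lies in only $O(\kappa n/(1-\mu))$ of the triples above. Apart from that many exceptions, each point of $Z_J$ is the only point of $Z_J$ on its line to $w$. Each such line contains a further point of $A\setminus Z_J$. Hence $|Z_J|\le(\frac12+o(1))n$, which contradicts minimality. So $\mu=1$.

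\subsection{There are finitely many heavy curves}
We follow the intermediate structure lemma of \cite{Cohen25}. Let $\Gamma\ne\Gamma'$ be heavy, and let $Q\subset A\cap\Gamma$ have size $\gtrsim n$. Discard the points of $\Gamma\cap\Gamma'$. Each point of $A$ completes $O(n)$ pairs of $Q\times(A\cap\Gamma')$ to a proper collinear triple.

Since $\mu=1$, some heavy curve $\Gamma''$ supplies the third point for $\gtrsim n^2$ of these pairs. By Theorem~\ref{thm:rsz}, $X=\Gamma\cup\Gamma'\cup\Gamma''$ is a cubic. By Lemma~\ref{lem:grids}(a), $Q$ contains an $O(1)$-grid of size $\gtrsim n$ in $\Gamma\setminus\Sing X$.

We may repeat this inside the new grid with another choice of $\Gamma'$. By Lemma~\ref{lem:grids}(b), the set $\Gamma\cap\Sing X$ cannot change. This set has at most two points and contains $\Gamma\cap\Gamma'$, with equality when $\Gamma$ is a conic. Thus:
\begin{itemize}
\item a heavy curve of degree $\ge3$ is the only heavy curve;
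\item a heavy conic is accompanied by at most one other heavy curve;
\item if all heavy curves are lines, each meets the others in at most two points, so they form a triangle or are concurrent.
\end{itemize}

If the list is infinite, then $\Gamma_1,\dots,\Gamma_J$ are concurrent lines for each fixed $J$. So $A$ lies on $m\le J+(\tau_J+o(1))n$ lines through their common point. For large $J$, the line $\Gamma_1$ contains more than $m$ other points of $A$. But a non-collinear set on $m$ concurrent lines has an ordinary line whenever one of those lines contains more than $m-2$ of its points besides the common point \cite[Theorem 2]{Cohen22}. This is a contradiction.

So the list is finite, and all but $o(n)$ points of $A$ lie on a curve of fixed degree. By Theorem~\ref{thm:cohen}, $A$ is a Fermat configuration for large $n$. This completes the proof of Theorem~\ref{thm:main}. \qed

\appendix
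\section{Proof of the energy inequality}

We prove \eqref{eq:energy}. The proof also applies over the valued extension obtained by fixing $\alpha_3$ in Step 2. For nonzero $a\ne b$, write
\[
\log|a-b|=\max(\log|a|,\log|b|)-q(a,b).
\]
For independent real random variables $\xi,\zeta$ with distribution functions $G,G'$,
\[
2\E\max(\xi,\zeta)-\E\max(\xi,\xi')-\E\max(\zeta,\zeta')=\int_\R(G-G')^2.
\]
So it remains to show that
\begin{equation}\label{eq:pd}
\E q(\alpha,\alpha')+\E q(\beta,\beta')-2\E q(\alpha,\beta)\ge0.
\end{equation}

At an infinite place, $q(a,b)=-\log|1-\omega|$, where $\omega$ is whichever of $a/b$ and $b/a$ has modulus $\le1$. For $0<\varrho<1$,
\[
-\log|1-\varrho\omega|=\sum_{j\ge1}\frac{\varrho^j}{j}\,e^{-j|\log|a|-\log|b||}\cos\bigl(j(\arg a-\arg b)\bigr).
\]
Each summand is a product of positive semidefinite kernels, so \eqref{eq:pd} holds for this sum. Since $|1-\omega|/2\le|1-\varrho\omega|\le2$, we may let $\varrho\to1$ by dominated convergence.

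At a finite place, $q(a,b)=\int_0^\infty\mathbf 1[a\sim_rb]\,dr$, where $a\sim_rb$ is the equivalence relation $|a-b|<e^{-r}\max(|a|,|b|)$. Fix $r$. Take the roots for $m$ separate indeterminates of each of the two kinds. Give those of type $\alpha$ weight $1/(km)$, and those of type $\beta$ weight $-1/(km)$.

The quadratic form of an equivalence relation is a sum of squares, so it is nonnegative on these weights. Pairs of roots belonging to the same indeterminate contribute $O(1/m)$. For two distinct indeterminates, the proportion of equivalent pairs depends only on their types, since it can be read from a Newton polygon. Letting $m\to\infty$ and integrating over $r$ gives \eqref{eq:pd}. \qed

\begin{thebibliography}{99}
\bibitem{AG} P. Aceto and M. Golla, \emph{Topological line arrangements with high multiplicities}, arXiv:2607.09398.
\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.
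\bibitem{Cohen22} A. Cohen, \emph{A Sylvester--Gallai result for concurrent lines in the complex plane}, Discrete Comput. Geom. 68 (2022).
\bibitem{Cohen25} A. Cohen, \emph{Sylvester--Gallai configurations on algebraic curves in $\C^2$}, arXiv preprint, August 2025.
\bibitem{Elekes} G. Elekes, \emph{On linear combinatorics I}, Combinatorica 17 (1997).
\bibitem{ES} G. Elekes and E. Szab\'o, \emph{How to find groups? (and how to use them in Erd\H{o}s geometry?)}, Combinatorica 32 (2012).
\bibitem{FRL} C. Favre and J. Rivera-Letelier, \emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. 335 (2006).
\bibitem{Gallagher} P. X. Gallagher, \emph{A larger sieve}, Acta Arith. 18 (1971).
\bibitem{GT} B. Green and T. Tao, \emph{On sets defining few ordinary lines}, Discrete Comput. Geom. 50 (2013).
\bibitem{HV} H. A. Helfgott and A. Venkatesh, \emph{How small must ill-distributed sets be?}, in Analytic Number Theory, Cambridge University Press, 2009.
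\bibitem{Hir} F. Hirzebruch, \emph{Arrangements of lines and algebraic surfaces}, in Arithmetic and Geometry II, Birkh\"auser, 1983.
\bibitem{KL} M. E. Kroeker and B. Lund, \emph{Ordinary lines, point degrees, and matroid density}, arXiv:2610.21415.
\bibitem{Langer} A. Langer, \emph{Logarithmic orbifold Euler numbers of surfaces with applications}, Proc. London Math. Soc. 86 (2003).
\bibitem{OpenAI} OpenAI, \emph{The weak pinned planar distance theorem}, preprint, 2026.
\bibitem{PRRW} G. Petridis, O. Roche-Newton, M. Rudnev and A. Warren, \emph{An energy bound in the affine group}, Int. Math. Res. Not. (2022).
\bibitem{Pollard} J. M. Pollard, \emph{A generalisation of the theorem of Cauchy and Davenport}, J. London Math. Soc. 8 (1974).
\bibitem{RSZ} O. E. Raz, M. Sharir and F. de Zeeuw, \emph{Polynomials vanishing on Cartesian products: the Elekes--Szab\'o theorem revisited}, Duke Math. J. 165 (2016).
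\bibitem{SSZ} A. Sheffer, E. Szab\'o and J. Zahl, \emph{Point-curve incidences in the complex plane}, Combinatorica 38 (2018).
\bibitem{Toth} C. D. T\'oth, \emph{The Szemer\'edi--Trotter theorem in the complex plane}, Combinatorica 35 (2015).
\bibitem{Ullmo} E. Ullmo, \emph{Positivit\'e et discr\'etion des points alg\'ebriques des courbes}, Ann. of Math. 147 (1998).
\bibitem{Zagier} D. Zagier, \emph{Algebraic numbers close to both $0$ and $1$}, Math. Comp. 61 (1993).
\bibitem{Zhang95} S. Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. 8 (1995).
\bibitem{Zhang98} S. Zhang, \emph{Equidistribution of small points on abelian varieties}, Ann. of Math. 147 (1998).
\end{thebibliography}

\end{document}
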